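\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\poly}{poly}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bits}{\{0,1\}}

\begin{document}

\title{Explicit Majority Selectors with Polylogarithmic Overhead:\\
Local Retrieval in Quantitative Group Testing\\ and Sampling without Entropy Loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In Quantitative Group Testing a hidden set or multiset over a domain of size $n$ is observed through the counts of its elements in fixed queries. Explicit systems of $k\polylog n$ queries for $k$ hidden elements are built from dispersers. Their guarantee is one-sided: a typical element is free of interference in \emph{some} of its queries. To read off a multiplicity when counts may be negative or results may be wrong, one needs the undisturbed queries to \emph{outvote} the others. The published explicit constructions with this property have a super-polylogarithmic overhead.

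We reduce the overhead to a polylogarithmic one by taking the vote along a tree of depth $O(\log\log n)$. This has two consequences. First, there is an explicit system of $k\polylog n$ queries from which all but $\varepsilon k$ multiplicities of any signed multiset can each be estimated in time $\polylog n$, even if $k$ results are arbitrary. Second, the mean of any function $\bits^m\to[0,1]$ can be estimated in polynomial time, with failure probability $\delta$, from $m+\lceil\log(1/\delta)\rceil$ random bits or from one sample of any source with that much min-entropy. Hence error reduction and weak-source simulation of two-sided randomized algorithms can be done with no loss of entropy. The number of queries is optimal up to a polylogarithmic factor, and the number of random bits up to an additive logarithmic term.
\end{abstract}

\section{Introduction}

Group Testing, which goes back to Dorfman~\cite{Dorfman}, asks for a short sequence of subsets (queries) of a domain $N$, $|N|=n$, that reveals an unknown set $K\subseteq N$ of at most $k$ elements. In the quantitative version with cap $\alpha$, query $Q$ returns $\min\{|Q\cap K|,\alpha\}$. Kowalski and Pajak~\cite{KP} constructed $k\polylog n$ non-adaptive queries for this problem when $\alpha\ge\sqrt k$. They proposed to use them for information retrieval and for streams of insertions and deletions, and they raised the matter of fault tolerance.

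Their Selectors under Interference, like the earlier explicit selectors~\cite{Indyk02,CK05}, rest on the dispersers of Ta-Shma, Umans and Zuckerman~\cite{TUZ}. A disperser ensures that almost every element has a query in which the other elements interfere little. This is enough when interference can only increase a result, since the smallest result is then the most accurate one. It is not enough when multiplicities can be negative or results can err in both directions. A reader who sees only the queries containing $x$ cannot then tell which of them to trust.

The usual remedy is to take the median of the results, which requires a lossless expander. No explicit lossless expander with polylogarithmic degree and $k\polylog n$ right vertices is known. In the language of extractors, it is not known how to keep all the entropy of a source using a logarithmic seed; see~\cite{GUV,DKSS,Vadhan}. The same obstacle separates one-sided from two-sided randomized algorithms. The former can be run on a weak source with only a logarithmic loss of entropy~\cite{TUZ}, while the known polynomial-time simulations of the latter lose an almost linear amount.

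In this paper we close the gap between the one-sided and the two-sided setting in both applications. We replace the median by an iterated median, and we construct hash functions for which the iterated median is correct.

\subsection{Our results}

\begin{table}[t]
\centering
\begin{tabular}{lll}
\toprule
Construction & Number of queries & Queries per element\\
\midrule
Codes~\cite{GM} & $k^2\polylog n$ & $k\polylog n$\\
Expanders~\cite{GUV}, constant $\beta>0$ & $k^{1+\beta}(\log n)^{O(1/\beta)}$ & $(\log n)^{O(1/\beta)}$\\
Expanders~\cite{TUZ,CRVW} & $k\cdot 2^{\poly(\log\log n)}$ & $2^{\poly(\log\log n)}$\\
\textbf{Theorem~\ref{thm:retrieval}} & $k\polylog n$ & $\polylog n$\\
\midrule
Random expanders (not explicit)~\cite{BIR} & $O(k\log(n/k))$ & $O(\log(n/k))$\\
\bottomrule
\end{tabular}
\caption{Query systems from which all but $k/100$ multiplicities of a signed multiset can be estimated, each from the queries containing the element.}
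\end{table}

\paragraph{Main result -- Majority selectors with polylogarithmic overhead.}
An $(n,k,\ell)$-Majority Selector under Interference (MSuI) is a family of hash functions on $N$ indexed by the leaves of a tree. Given any non-negative weights on $N$, call a leaf clean for $x$ if the elements colliding with $x$ there carry at most a $1/k$ fraction of the total weight. We require that, for all but $\ell$ elements $x$, the clean leaves contain the leaves of a subtree in which every node keeps a $1-\eta$ fraction of its children. The formal statement is Definition~\ref{def:msui}.

\begin{theorem}\label{thm:main}
Fix $\eta\in(0,1/4]$. For all integers $1\le\ell<n$ and $k\ge\ell$ there is an $(n,k,\ell)$-MSuI consisting of $(k/\ell)\polylog n$ hash functions, each with $k\polylog n$ values and computable in time $\poly(\log n,\log k)$. Its tree has depth $O(\log\log n)$. The parents of the leaves have at least $k/(\eta\ell)$ children each, and all other nodes have $O(1)$ children.
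\end{theorem}

The construction is modelled on the sorting network of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS83}, with information in the place of keys. An element is represented by a short name and a ladder of registers of doubling lengths. The longer a register is, the less information about the element it misses. One stage halves the excess length of the name and moves information one rung down the ladder, using a seed of \emph{constant} length. Such a stage necessarily loses some information, and it fails for a constant fraction of the seeds. The lost information is fetched back from the higher rungs in later stages, and the failing seeds are outvoted by their siblings. After $O(\log\log n)$ stages the excess length is $O(\log\log n)$.

\paragraph{Local and fault-tolerant retrieval.}
For $f\in\R^N$ let $f_{-k}$ denote $f$ with its $k$ entries of largest magnitude set to zero. A query $Q$ has the result $\min\{\sum_{x\in Q}f_x,\alpha\}$.

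\begin{theorem}\label{thm:retrieval}
For all $1\le\ell\le k<n$ there is an explicit sequence of $(k^2/\ell)\polylog n$ queries, with every element in $(k/\ell)\polylog n$ of them, and an estimator that computes a number $\hat f_x$ from the results of the queries containing $x$ in time $(k/\ell)\polylog n$. For every cap $\alpha\in[1,\infty]$ and every $f\in\R^N$, even if $k$ results are replaced by arbitrary values, all but at most $2\ell$ elements $x$ satisfy
\[
\bigl|\hat f_x-\min\{f_x,\alpha\}\bigr|\le \|f_{-k}\|_1/k .
\]
\end{theorem}

If $f$ has at most $k$ non-zero entries, the right side is zero. For $\ell=\Omega(k)$ there are $k\polylog n$ queries, and updates and lookups take polylogarithmic time.

\paragraph{Sampling without entropy loss.}

\begin{theorem}\label{thm:sampler}
There is a deterministic algorithm that, given integers $\nu>m\ge1$, a number $\varepsilon\in(0,1)$, a string $x\in\bits^\nu$ and oracle access to $g:\bits^m\to[0,1]$, runs in time $\poly(\nu/\varepsilon)$, reads $g$ non-adaptively and outputs a number. For every $g$, this number is within $\varepsilon$ of the mean of $g$ for all but at most $2^m$ strings $x$.
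\end{theorem}

Thus the failure probability is at most $\delta$ whenever $x$ has min-entropy at least $m+\log(1/\delta)$. The best previous bound known to us for polynomial time is $(1+1/\polylog\nu)(m+\log(1/\delta))$, from~\cite{DKSS,TU12}.

\paragraph{Lower bound.}
Standard arguments, which we include for completeness, show that little room is left in either application.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item[(a)] Let $\alpha=1$, $1\le e\le k/6$ and $k\le n/2$. If some decoder misclassifies at most $e$ elements for every hidden set of size at most $k$, then there are $\Omega(\min\{k^2/e,\,n/e\})$ queries.
\item[(b)] If an algorithm reads at most $t<2^{m-1}$ values of $g$ and estimates its mean within $1/4$ with failure probability $\delta<1/2$, then it uses at least $m+\log(1/\delta)-\log t-3$ random bits.
\end{enumerate}
\end{theorem}

\paragraph{What is not proved.}
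We do not construct optimal lossless expanders or extractors. The clean leaves win the iterated vote, but they may be a small fraction of all leaves. Accordingly, the sampler of Theorem~\ref{thm:sampler} is not an averaging sampler. The exponents hidden in $\polylog$ and $\poly$ are large constants.

\paragraph{Document structure.}
Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:model} gives the definitions. Section~\ref{sec:constr} states two tools and derives Theorem~\ref{thm:main} from them. Theorems~\ref{thm:retrieval} and~\ref{thm:sampler} are proved in Section~\ref{sec:app}, the tools in Section~\ref{sec:tools}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:future} lists open problems.

\section{Previous and related work}\label{sec:related}

Explicit selectors of size $k\polylog n$ were obtained from dispersers by Indyk~\cite{Indyk02} and by Chlebus and Kowalski~\cite{CK05}. Kowalski and Pajak~\cite{KP} added control of the interference from a second set. Existential and lower bounds for selectors are in~\cite{DGV}. Cheraghchi~\cite{Cheraghchi} derived noise-resilient testing schemes from extractors and lossless condensers, and these schemes inherit the overhead of those objects.

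Estimating a multiplicity by a median of counters is the idea of Count-Sketch~\cite{CCF}, which is randomized. A deterministic sketch that is accurate on \emph{all} coordinates is given in~\cite{GM}, and any such sketch needs $\Omega(k^2)$ space~\cite{Ganguly}. Exceptional elements are therefore unavoidable in Theorem~\ref{thm:retrieval}. Berinde, Indyk and Ru\v zi\'c~\cite{BIR} analysed the median estimator on lossless expanders. The explicit expanders have either $k^{1+\beta}$ right vertices~\cite{GUV} or quasi-polylogarithmic degree~\cite{TUZ,CRVW}.

Averaging samplers are equivalent to extractors~\cite{Zuc97}. For a source of $\nu$ bits, a seed of length $O(\log\nu)$ suffices to extract any constant fraction of the entropy~\cite{GUV}, and even a $1-1/\polylog\nu$ fraction~\cite{DKSS,TU12}. The standard bound for extracting all of it is $O(\log^2\nu)$~\cite{GUV}, and this is still the bound used in recent work such as~\cite{Li26}. Xun and Zuckerman~\cite{XZ} nearly minimize the number of samples while using $m+O(\log(1/\delta))$ random bits; see also~\cite{CW}.

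Our proof borrows several ideas. Invariants that decay geometrically with the distance from the target come from~\cite{AKS83}. Keeping discarded bits in a buffer, and using a spectral expander to push the entropy deficiency into a short block, come from~\cite{GW,CRVW}. Condensers with a constant seed were introduced in~\cite{BKSSW,Raz}, and our basic condenser is a symmetric variant of Zuckerman's point--line condenser~\cite{Zuc07}. Repeating a condenser on the remaining entropy is due to Wigderson and Zuckerman~\cite{WZ}. A close link between condensers and Kolmogorov complexity is developed in~\cite{BZ}. To our knowledge, the ladder and its use with iterated medians have not been published.

\section{The model and the problem}\label{sec:model}

Logarithms are binary, $[b]=\{1,\dots,b\}$ and $\nu=\lceil\log n\rceil$. We identify the elements of $N$ with distinct $\nu$-bit strings. The hidden object is a vector $f\in\R^N$; for a hidden set it is the indicator vector. The queries are fixed in advance, and an adversary who knows them chooses $f$ and the faulty results.

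All our trees are rooted and have all leaves at the same depth. A set $Y$ of nodes of depth $d$ is \emph{$\eta$-thick} if there is a subtree containing the root in which every node of depth less than $d$ keeps at least a $1-\eta$ fraction of its children, and whose nodes of depth $d$ all lie in $Y$.

Given numbers at the leaves, assign to each inner node a median of the numbers at its children. The number at the root is the \emph{iterated median}. The following is immediate by induction from the leaves.

\begin{fact}\label{fact:median}
Consider a subtree containing the root in which every inner node keeps more than half of its children. If the numbers at its leaves lie in an interval, then so does the iterated median.
\end{fact}

\begin{definition}\label{def:msui}
An $(n,k,\ell)$-MSuI with parameter $\eta$ is a tree with a function $h_y:N\to[M]$ at each leaf $y$, such that the following holds for every $w:N\to\R_{\ge0}$. Call $y$ \emph{clean} for $x$ if
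\[
\sum_{x'\ne x:\ h_y(x')=h_y(x)} w(x')\ \le\ \|w\|_1/k .
\]
Then, for all but at most $\ell$ elements $x\in N$, the leaves that are clean for $x$ form an $\eta$-thick set.
\end{definition}

The queries of an MSuI are the sets $h_y^{-1}(i)$, one for each pair $(y,i)$. The query of $x$ at leaf $y$ is the one with $i=h_y(x)$.

\section{Polynomial-time construction}\label{sec:constr}

\subsection{Combinatorial tools}

\paragraph{Description length.}
We measure information by the prefix Kolmogorov complexity $H(u\mid z)$. It appears only in the analysis, and no algorithm computes it. We use the following standard properties~\cite{LV}.
\begin{enumerate}
\item[(C1)] At most $2^r$ strings $u$ have $H(u\mid z)\le r$, and they can be enumerated given $z$ and $r$.
\item[(C2)] Suppose that a fixed algorithm enumerates a set of at most $2^r$ strings, given $z$ and a constant number of non-negative integers. If $r$ and these integers are at most $a$, then every member $u$ has $H(u\mid z)\le r+O(\log(a+2))$.
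\item[(C3)] $H(u\mid z)\le H(u'\mid z)+H(u\mid u',z)+O(1)$. Also, $H(u\mid z)$ grows by at most $O(1)$ if $u$ is replaced by a string computed from $(u,z)$, or $z$ by a string from which $z$ is computed, by a fixed algorithm.
\item[(C4)] If $u'$ is computed from $(u,z)$ by a fixed algorithm, then
\[
H(u\mid u',z)\le H(u\mid z)-H(u'\mid z)+O\bigl(\log(H(u'\mid z)+2)\bigr).
\]
\end{enumerate}
Property (C4) follows from the identity $H(u,u'\mid z)=H(u'\mid z)+H(u\mid u',H(u'\mid z),z)+O(1)$ by removing the number $H(u'\mid z)$ from the condition. It will matter that the error depends only on $H(u'\mid z)$. Seeds from a range of constant size can be added to or removed from a condition at cost $O(1)$. We use this remark and (C3) without further mention.

\paragraph{Compressor.}
The first tool shortens a string almost to a known bound on its complexity. What it loses is a small fraction of the \emph{actual} complexity, however small that is.

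\begin{lemma}\label{lem:compress}
For every $\gamma\in(0,1)$ there are constants $b$ and $L_0$ with the following property. For all integers $L\ge L_0$ and $0\le p\le L$ there are maps
$G^{p}_y:\bits^L\to\bits^{p+\lfloor\gamma L\rfloor}$, $y\in[b]$, computable in time $\poly(L)$. If $z$ determines $L$ and $p$, and $h=H(u\mid z)\le p$, then all but a $\gamma$ fraction of the seeds $y$ satisfy
\[
H(u\mid G^p_y(u),z)\le\gamma h+O(1).
\]
\end{lemma}

\paragraph{Splitter.}
The second tool moves the redundancy of a long string into a short block.

\begin{lemma}\label{lem:split}
For every integer $b\ge1$ there is a constant $C_0$ with the following property. Let $\kappa\le\nu$ and $C_0\log(2\nu)\le s\le2\nu$. From $Z\in\bits^{\kappa+3s}$ and $y\in[b]$ one can compute in time $\poly(\nu)$ strings $U_y$ and $V$ such that:
\begin{enumerate}
\item[(i)] their lengths depend only on $\kappa$ and $s$, with $|U_y|+|V|=\kappa+3s$ and $3s\le|V|\le(3b+1)s$;
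\item[(ii)] $Z$ can be computed from $U_y$, $V$, $y$ and $s$;
\item[(iii)] if $z$ determines $\kappa$ and $s$, and $H(Z\mid z)\le\kappa+s/20$, then $H(V\mid U_y,z)\le|V|-11s/4$ for all but at most $18$ seeds $y$.
\end{enumerate}
\end{lemma}

\subsection{Construction of queries and analysis}

\paragraph{Parameters.}
Decreasing $\eta$ if necessary, assume that $1/\eta$ is an integer. Put
\[
b_1=\frac{72}{\eta},\qquad B=3b_1+1,\qquad j_0=3+\lceil\log B\rceil,\qquad
\Lambda=\frac{16}{\eta},\qquad \gamma=\frac{\eta}{256(B+\Lambda^{j_0})}.
\]
Note that $\gamma\le\eta/4$ and $\gamma(B+4)\le1/16$. We use Lemma~\ref{lem:split} with $b_1$ seeds, and Lemma~\ref{lem:compress} with this $\gamma$; let $b_2$ be the number of seeds in the latter. All constants below may depend on $\eta$.

Let $\kappa=\lceil\log(\ell+1)\rceil\le\nu$. Let $s_0$ and $s_*$ be the least powers of two that are at least $\nu$ and $C\log(2\nu)$, respectively, where the large constant $C$ is chosen last. A node of depth $i$ has \emph{scale} $s_0/2^i$. Let $t$ be the first depth at which the scale is at most $s_*$, so $t\le\log(2\nu)$. Every node of depth less than $t$ has one child for each triple $(y_1,y_2,y_3)\in[b_1]\times[b_2]\times[b_2]$.

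\paragraph{Algorithm computing the names.}
At a node $v$ of scale $s$, an element $x$ has a \emph{name} $W=W_v(x)$ of $\kappa+s$ bits and \emph{registers} $R_j$ of $2^js$ bits, for $j\ge1$. Shorter strings are padded with zeros. Whenever $2^js\ge\nu$, the register $R_j$ is $x$ itself, so only $O(\log\nu)$ registers have to be stored. At the root the name is $x$ as well.

At the child $(y_1,y_2,y_3)$ of $v$, the name $W'$ and the registers $R'_j$ are computed as follows.
\begin{enumerate}
\item Apply Lemma~\ref{lem:split} to $Z=(W,R_1)$ with seed $y_1$, obtaining $U$ and $V$.
\item Set $W'=\bigl(U,\ G^{|V|-11s/4}_{y_2}(V)\bigr)$.
\item For each $j\ge1$ with $2^{j-1}s<\nu$, set $R'_j=\bigl(T_j,\ G^{s/4}_{y_3}(X_j)\bigr)$, where
\[
X_j=(V,R_{j+1}),\qquad
T_j=\begin{cases}(V,R_{j-3})&\text{if } j\ge j_0,\\ \text{the empty string}&\text{if } j<j_0.\end{cases}
\]
\end{enumerate}
All the registers use the same seed $y_3$. The new strings fit the scale $s/2$. Indeed,
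\[
|W'|\le\kappa+s/4+\gamma Bs\le\kappa+s/2 .
\]
Moreover $|T_j|\le2^{j-2}s$ by the choice of $j_0$, and the second part of $R_j'$ has at most $s/4+\gamma(B+2^{j+1})s\le2^{j-2}s$ bits.

The next lemma says that the final name almost identifies the element, at a thick set of nodes. Write $P=2^{s_*}=\poly(\nu)$.

\begin{lemma}\label{lem:ladder}
Let $E\subseteq N$ with $|E|\le2^\kappa$. There are sets $\cL(v,W)$ of size at most $P$, indexed by the nodes $v$ of depth $t$ and by strings $W$, such that for every $x\in E$ the set $\{v: x\in\cL(v,W_v(x))\}$ is $\eta$-thick.
\end{lemma}

\begin{proof}
All complexities in this proof are conditioned on $\nu$, $\kappa$ and $E$, which we omit from the notation. Fix $x\in E$. Its position in $E$ shows that $H(x)\le\kappa+O(1)$.

For a node $v$ of depth $i$ and scale $s$, let $R_0$ be the empty string and define
\[
g_j=H(x\mid v,j,W,R_j),\qquad \tau=c_1(i+1),\qquad e_j=\max\{g_j-\tau,0\},\qquad
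\Psi=\sum_{j\ge0}\Lambda^je_j .
\]
Here $c_1$ is a constant exceeding all the $O(1)$ terms below; none of these terms depends on $c_1$, $C$, $j$ or $v$. We take $C$ so large that $\tau\le s_*/16$ at all depths up to $t$. If $R_j$ is $x$ itself, then $e_j=0$, so the sum is finite. Call $v$ \emph{good} if $\Psi\le s/16$. At the root $\Psi=0$.

\medskip\noindent
\textsf{Claim:} If $v$ is good and has depth less than $t$, then at least a $1-\eta$ fraction of its children are good.

\medskip
We use primes for the quantities at a child, and we treat the three seeds in turn.

\emph{The seeds $y_1$ and $y_2$.} The string $Z$ is computed from $x$ and $v$, so $H(Z\mid v)\le\kappa+O(1)\le\kappa+s/20$. By Lemma~\ref{lem:split}, all but an $\eta/4$ fraction of the seeds $y_1$ give $H(V\mid U,v)\le|V|-11s/4$. For such $y_1$, Lemma~\ref{lem:compress} with the condition $(U,v)$ shows that all but an $\eta/4$ fraction of the seeds $y_2$ give
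\begin{equation}\label{eq:V}
H(V\mid v,W')\le\gamma Bs+O(1).
\end{equation}
Fix such $y_1$ and $y_2$. From $W'$ and $V$ one can compute $Z$, and hence $W$ and $R_1$.

For $j\ge0$ put $z_j=(v,j,W',T_j)$, with $T_0$ empty, and $a_j=H(x\mid z_j)$. If $j\ge j_0$, then $z_j$ yields $W$ and $R_{j-3}$, so $a_j\le g_{j-3}+O(1)$. If $j<j_0$, we first describe $V$ using~\eqref{eq:V}, and get $a_j\le g_1+\gamma Bs+O(1)$. In both cases
\begin{equation}\label{eq:a}
a_j\le\tau+\phi_j+O(1),\qquad\text{where }
\phi_j=\begin{cases}e_{j-3}&\text{if } j\ge j_0,\\ e_1+\gamma Bs&\text{if } j<j_0.\end{cases}
\end{equation}
Since $v$ is good, $\phi_j\le s/8$. For $j=0$, and for every $j$ handled in step~3, the condition in $g'_j$ yields $z_j$. Thus $g'_j\le a_j+O(1)$. As $\tau'=\tau+c_1$, for every $y_3$ we have
\begin{equation}\label{eq:always}
e'_j\le\phi_j .
\end{equation}
For all other $j$ we have $e'_j=0$.

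\emph{The seed $y_3$.} Consider a $j$ handled in step~3, and let
\[
h_j=H(X_j\mid z_j),\qquad d_j=H(x\mid X_j,z_j).
\]
The pair $(X_j,z_j)$ yields $W$ and $R_{j+1}$, so
\begin{equation}\label{eq:d}
d_j\le\tau+e_{j+1}+O(1).
\end{equation}
The string $X_j$ is computed from $x$, $v$ and $j$. This has two consequences. First, $h_j\le a_j+O(1)\le3s/16+O(1)\le s/4$. Second, (C4) gives $d_j\le a_j-h_j+O(\log(h_j+2))\le a_j-h_j/2+O(1)$, that is,
\begin{equation}\label{eq:h}
h_j\le2(a_j-d_j)+O(1).
\end{equation}
By Lemma~\ref{lem:compress}, all but a $\gamma$ fraction of the seeds $y_3$ satisfy $H(X_j\mid G^{s/4}_{y_3}(X_j),z_j)\le\gamma h_j+O(1)$. For these seeds, \eqref{eq:h}, \eqref{eq:d} and \eqref{eq:a} give
\[
g'_j\le\gamma h_j+d_j+O(1)\le(1-2\gamma)d_j+2\gamma a_j+O(1)\le\tau+e_{j+1}+2\gamma\phi_j+O(1),
\]
so $e'_j\le e_{j+1}+2\gamma\phi_j$. Using~\eqref{eq:always} for the other seeds, we obtain
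\[
\mathbb E_{y_3}\,e'_j\le e_{j+1}+3\gamma\phi_j .
\]

\emph{The potential.} Multiply by $\Lambda^j$, sum over $j\ge1$, and add the bound $e'_0\le e_1+\gamma Bs$. This gives
\begin{align*}
\mathbb E_{y_3}\Psi'
&\le\frac{\Psi}{\Lambda}+\gamma Bs+3\gamma\Bigl(\Lambda^3\Psi+\Lambda^{j_0}\frac s8\Bigr)\\
&\le\frac{\eta s}{256}+\gamma(B+\Lambda^{j_0})s=\frac{\eta s}{128}.
\end{align*}
By Markov's inequality, $\Psi'>s/32$ for at most an $\eta/4$ fraction of the seeds $y_3$. The children have scale $s/2$, so altogether at most a $3\eta/4$ fraction of them are not good. This proves the Claim.

\medskip
By the Claim, the good nodes of depth $t$ form an $\eta$-thick set. At each of them $g_0\le\tau+s_*/16\le s_*$. So we may take $\cL(v,W)=\{u\in N:H(u\mid v,0,W,R_0)\le s_*\}$. This set does not depend on $x$, and it has at most $P$ members by (C1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
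There are $D=(b_1b_2^2)^t=\poly(\nu)$ nodes of depth $t$. Let $q$ be the least power of two that is at least $DP\nu k/(\eta\ell)$. Give each node $v$ of depth $t$ one child $(v,a)$ for every $a\in\F_q$, and define
\[
h_{(v,a)}(x)=\Bigl(W_v(x),\ \sum_{i=1}^{\nu}x_ia^{i-1}\Bigr),
\]
where $x_1,\dots,x_\nu$ are the bits of $x$. There are $Dq=(k/\ell)\polylog n$ leaves. Each function has at most $2^\kappa Pq=k\polylog n$ values and is computable in the stated time.

Let $w$ be a weight function; we may assume that it is not zero. Suppose that there is a set $E$ of $\ell+1$ elements, none of which has an $\eta$-thick set of clean leaves. Apply Lemma~\ref{lem:ladder} to $E$.

Call a pair $(v,W)$ \emph{heavy} if the elements named $W$ at $v$ have total weight greater than $DP\|w\|_1/\ell$. For each $v$ there are at most $\ell/(DP)$ heavy pairs. The lists $\cL(v,W)$ of all heavy pairs therefore contain at most $\ell$ elements in total, and some $x\in E$ is in none of them. By Lemma~\ref{lem:ladder}, the nodes $v$ for which $(v,W_v(x))$ is not heavy form an $\eta$-thick set.

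Fix such a node. Two distinct polynomials of degree less than $\nu$ agree at fewer than $\nu$ points. So, for uniform $a$, the expected weight of the other elements that collide with $x$ at $(v,a)$ is at most
\[
\frac{\nu}{q}\cdot\frac{DP\|w\|_1}{\ell}\le\frac{\eta\|w\|_1}{k}.
\]
By Markov's inequality at least a $1-\eta$ fraction of the children of $v$ are clean for $x$. Hence the clean leaves of $x$ form an $\eta$-thick set, contrary to the choice of $E$.
\end{proof}

\section{Applications}\label{sec:app}

In this section $\eta=1/4$.

\paragraph{Retrieval from signed multisets with faulty results.}

\begin{proof}[Proof of Theorem~\ref{thm:retrieval}]
Use the queries of the $(n,9k,\ell)$-MSuI from Theorem~\ref{thm:main}. The parents of its leaves have $q\ge36k/\ell$ children. Let $\hat f_x$ be the iterated median of the results of the queries of $x$. The bounds on size and time follow from Theorem~\ref{thm:main}.

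Put $\theta=\|f_{-k}\|_1/k$, and suppose that the estimate is off by more than $\theta$ on a set $E$ of $2\ell+1$ elements. Let $S$ consist of $E$ and the $k$ coordinates that are zeroed in $f_{-k}$, so $|S|\le4k$. Define $w(x)=2$ on $S$ and $w(x)=|f_x|/\theta$ outside $S$. (If $\theta=0$, then $f$ vanishes outside $S$, and we put $w=0$ there.) Then $\|w\|_1\le9k$.

At a leaf that is clean for $x$, the other elements of the query of $x$ have total weight at most $1$. So none of them is in $S$, and their entries sum to at most $\theta$ in absolute value. Capping at $\alpha$ does not increase distances. The true result of this query is therefore within $\theta$ of $\min\{f_x,\alpha\}$.

At least $\ell+1$ elements of $E$ have a thick set of clean leaves. A clean query of one element of $E$ contains no other element of $E$, so each faulty query is a clean query of at most one of them. Hence one of these elements, say $x$, has at most $k/(\ell+1)<q/4$ faulty clean queries. Delete the corresponding leaves from its subtree. Every inner node still keeps more than half of its children. By Fact~\ref{fact:median}, $\hat f_x$ is within $\theta$ of $\min\{f_x,\alpha\}$, a contradiction.
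\end{proof}

For a stream of insertions and deletions, keep one counter per query. With $\ell=\lceil\varepsilon k\rceil$ for a constant $\varepsilon>0$, this is a deterministic sketch with $k\polylog n$ counters in which an update or a lookup touches $\polylog n$ of them. The sketch is linear, so subtracting the sketches of two databases gives lookups into their difference.

\paragraph{Sampling, error reduction and weak sources.}
Here and in Section~\ref{ssec:split} we use the Gabber--Galil expander.

\begin{fact}[\cite{GG}; see {\cite[Section~8]{HLW}}]\label{fact:GG}
For every even $r\ge2$ there is an $8$-regular undirected multigraph on $\bits^r$ whose edges are given by $8$ permutations, each computable and invertible in time $\poly(r)$. Its random-walk matrix has norm at most $\lambda=5\sqrt2/8<2^{-1/6}$ on the vectors orthogonal to the constants.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:sampler}]
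Take the $(2^\nu,4\ell,\ell)$-MSuI with $\ell=2^{m-1}$. It has $\poly(\nu)$ leaves and at most $\Gamma2^m$ queries, for an integer $\Gamma=\poly(\nu)$. Let $m'\in\{m,m+1\}$ be even, and regard $g$ as a function on $\bits^{m'}$ that depends on the first $m$ bits. Number the queries consecutively, and assign to the $i$-th query the point $i\bmod2^{m'}$. Each point is assigned to at most $\Gamma$ queries.

As in~\cite{GW}, define the \emph{value} of a point to be the average of $g$ over the endpoints of all $8^d$ walks of length $d$ from it, in the graph of Fact~\ref{fact:GG}. Here $d$ is the least integer with $\lambda^{2d}\le\varepsilon^2/(4\Gamma)$, so $8^d=\poly(\nu/\varepsilon)$. On input $x$, the algorithm writes at each leaf the value of the point assigned to the query of $x$, and outputs the iterated median.

The mean squared deviation of the values from the mean of $g$ is at most $\lambda^{2d}$. Hence at most $2^{m'}/(4\Gamma)$ points deviate by more than $\varepsilon$. They are assigned to at most $\ell$ queries, which we call faulty.

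Suppose that the algorithm fails on a set $E$ of $2\ell+1$ strings, and let $w$ be the indicator of $E$. Since $(2\ell+1)/(4\ell)<1$, a clean query of an element of $E$ contains no other element of $E$. At least $\ell+1$ elements of $E$ have a thick set of clean leaves, and so one of them has no faulty clean query. By Fact~\ref{fact:median} the algorithm succeeds on it, a contradiction. Thus the algorithm fails on at most $2\ell=2^m$ strings.
\end{proof}

Now take a polynomial-time algorithm that uses $m$ random bits and has two-sided error $1/3$. Let $g$ indicate acceptance and put $\varepsilon=1/7$. Theorem~\ref{thm:sampler} gives an algorithm that, on each input, errs on at most $2^m$ of its $2^\nu$ random strings, with running time polynomial in the input length and $\nu$. Its error is at most $\delta$ on $m+\lceil\log(1/\delta)\rceil$ uniform bits, and also on any $\nu$-bit source of min-entropy at least $m+\log(1/\delta)$.

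\section{Constructions of combinatorial tools}\label{sec:tools}

\subsection{Polynomial-time construction of the compressor}

We need two incidence bounds over $\F=\F_{2^r}$ with $r$ prime. The first is the theorem of Bourgain, Katz and Tao~\cite{BKT,BGK}, in the form stated for these fields in~\cite{Zuc07}: for an absolute constant $\zeta>0$, at most $M$ points and at most $M$ lines in $\F^2$ have $O(M^{3/2-\zeta})$ incidences whenever $M\le|\F|^{1.9}$. The second, due to Vinh~\cite{Vinh}, bounds the number of incidences by $M^2/|\F|+|\F|^{1/2}M$ for every $M$. We may assume that $\zeta\le1/10$. Together they show that for all $M\ge1$ the number of incidences is
\begin{equation}\label{eq:inc}
O\bigl(M^{3/2-\zeta}+M^2/2^r\bigr).
\end{equation}
Arithmetic in binary fields can be set up deterministically in polynomial time~\cite{Shoup}.

For $y\in\F$ define $A_y:\F^3\to\F^2$ by
\[
A_y(a,b,c)=(a+yb,\ c+yab).
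\]

\begin{lemma}\label{lem:basic}
Fix a constant $b_0\le2^r$, and let $y$ range over the first $b_0$ elements of $\F$. Let $u\in\F^3$, let $z$ determine $r$, and put $h=H(u\mid z)$. Then all but at most one $y$ satisfy
\[
H(A_y(u)\mid z)\ge\min\Bigl\{\frac{h}{3/2-\zeta},\ \frac{h+r}{2}\Bigr\}-O(\log(h+2)).
\]
\end{lemma}

\begin{proof}
Take $y\ne y'$ and put $d=y+y'\ne0$. For a triple $(a,b,c)$ write $A_y(a,b,c)=(\xi,\omega)$ and $A_{y'}(a,b,c)=(\xi',\omega')$. These two pairs determine the triple. In characteristic two,
\[
\xi\xi'=a^2+d\,ab+yy'b^2,\qquad y'\xi^2+y\xi'^2=d\,(a^2+yy'b^2),\qquad \omega+\omega'=d\,ab .
\]
Therefore
\[
\omega+y'\xi^2/d=\xi'\cdot\xi+\bigl(\omega'+y\xi'^2/d\bigr).
\]
This says that the point $(\xi,\ \omega+y'\xi^2/d)$ lies on the line with slope $\xi'$ and intercept $\omega'+y\xi'^2/d$. The point is an injective function of $(\xi,\omega)$, and the line is an injective function of $(\xi',\omega')$.

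Let $g=\max\{H(A_y(u)\mid z),H(A_{y'}(u)\mid z)\}$, so $g\le h+O(1)$. By (C1) and~\eqref{eq:inc}, the triples whose two images both have complexity at most $g$ given $z$ form an enumerable set of size $O(2^{(3/2-\zeta)g}+2^{2g-r})$. This set contains $u$. By (C2),
\[
h\le\max\{(3/2-\zeta)g,\ 2g-r\}+O(\log(h+2)).
\]
So among any two seeds at least one satisfies the claimed inequality.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Let $\sigma\in(0,\gamma/2)$ be a small constant, fixed below.

\emph{Step 1: a short piece with high entropy rate.} Consider the function
\[
\psi(\rho)=\min\Bigl\{\frac{\rho}{1-2\zeta/3},\ \frac{3\rho+1}{4}\Bigr\}.
\]
It is increasing, concave and $2$-Lipschitz. It fixes $0$ and $1$, and $\psi(\rho)>\rho$ on $(0,1)$. So there is a constant $d$ such that $\beta=(2/3)^d\le\sigma$ and the $d$-th iterate satisfies $\psi^{(d)}(\sigma)\ge1-\sigma$. By concavity and monotonicity, $\psi^{(d)}(\rho)\ge(1-\sigma)\min\{1,\rho/\sigma\}$ for all $\rho\ge0$.

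Starting from $u_0=u$, obtain $u_{i+1}$ from $u_i$ as follows. Let $r_i$ be the least prime that is at least $|u_i|/3$. Pad $u_i$ to an element of $\F_{2^{r_i}}^3$, and apply $A_y$ with a fresh seed $y$ out of $b_0$ values. We call $u_d$ a \emph{piece}. We have $r_i\ge(2/3)^iL/3$. By the prime number theorem, $|u_d|\le(1+\sigma)\beta L$ when $L$ is large enough.

Put $\rho_i=H(u_i\mid z)/((2/3)^iL)$, and note that $H(u_i\mid z)\le h+O(1)$. By Lemma~\ref{lem:basic}, at each step all but one seed give $\rho_{i+1}\ge\psi(\rho_i)-O(\log(h+2)/L)$. So, except with probability at most $d/b_0$ over the seeds,
\begin{equation}\label{eq:piece}
H(u_d\mid z)\ge(1-\sigma)\beta\min\{L,\ h/\sigma\}-O(\log(h+2)).
\end{equation}
This holds for every condition $z$ that determines $L$, with $h=H(u\mid z)$.

\emph{Step 2: many pieces.} Let $G^p_y(u)$ be the concatenation of $T_1+T_2$ pieces of $u$ with independent seeds, where
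\[
T_1=\Bigl\lceil\frac{p}{(1-\sigma)\beta L}\Bigr\rceil,\qquad
T_2=\Bigl\lceil\frac{\sigma\ln(1/\sigma)}{(1-\sigma)\beta}\Bigr\rceil .
\]
Its length is at most
\[
\frac{1+\sigma}{1-\sigma}\bigl(p+\sigma\ln(1/\sigma)L\bigr)+2(1+\sigma)\sigma L .
\]
As $p\le L$, we can fix $\sigma$ so small that this is at most $p+\gamma L$, and pad the result. The number of pieces is at most a constant $T$ that does not depend on $b_0$. Put $b_0=\lceil dT/\gamma\rceil$ and $b=b_0^{dT}$, and then take $L_0$ large enough.

Let $h_i$ be the complexity of $u$ given $z$ and the first $i$ pieces. Apply~\eqref{eq:piece} to each piece, with the earlier pieces added to the condition, and then apply (C4). Except with probability at most $dT/b_0\le\gamma$, for all $i$ we get
\[
h_{i+1}\le\varphi(h_i)+O(\log(h+2)),\qquad\text{where }\varphi(e)=e-(1-\sigma)\beta\min\{L,\ e/\sigma\}.
\]
Since $\beta\le\sigma$, the function $\varphi$ is non-negative, non-decreasing and $1$-Lipschitz on $[0,\infty)$. Thus the last $h_i$ is at most $\varphi^{(T_1+T_2)}(h)+O(\log(h+2))$.

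While $e\ge\sigma L$, the function $\varphi$ subtracts $(1-\sigma)\beta L$ from $e$. Since $h\le p$, it follows that $\varphi^{(T_1)}(h)\le\min\{h,\sigma L\}$. On $[0,\sigma L]$ the function $\varphi$ multiplies its argument by $1-(1-\sigma)\beta/\sigma$, so $T_2$ further steps reduce the value to at most $\sigma h$. Finally, $\sigma h+O(\log(h+2))\le\gamma h+O(1)$.
\end{proof}

\subsection{Polynomial-time construction of the splitter}\label{ssec:split}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
If $\kappa+3s\le3bs+1$, let $V=Z$ and let $U_y$ be empty. Then $H(V\mid U_y,z)\le\kappa+s/20+O(1)\le|V|-11s/4$ for every $y$.

Otherwise write $Z=(U_0,V)$, where $|V|\in\{3bs,3bs+1\}$ and $|U_0|$ is even. Read the first $3bs$ bits of $V$ as a walk of $bs$ steps from $U_0$ in the graph of Fact~\ref{fact:GG}, and let $U_y$ be the vertex reached after $ys$ steps. The steps are invertible, so (i) and (ii) hold.

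Suppose that a set $Y$ of $19$ seeds violates (iii). For $y\in Y$, property (C4) gives
\begin{equation}\label{eq:chain}
|V|-\frac{11s}{4}<H(V\mid U_y,z)\le H(Z\mid z)-H(U_y\mid z)+O(\log(2\nu)).
\end{equation}
Let $r=\max_{y\in Y}H(U_y\mid z)$. From~\eqref{eq:chain} and $H(Z\mid z)\le\kappa+s/20$ we get
\[
r\le|U_0|-s/5+O(\log(2\nu))\le|U_0|-s/6,
\]
provided that $C_0$ is large. Let $S$ be the set of vertices of complexity at most $r$ given $z$. Then $|S|\le2^r$, so $S$ has density $\mu\le2^{-s/6}$.

We count the strings $Z$ for which $U_y\in S$ for all $y\in Y$, by the usual hitting argument~\cite{AKS87}. Let $\Pi$ be the coordinate projection onto $S$, and let $A$ be the random-walk matrix. For $i\ge s$ we have $\|\Pi A^i\Pi\|\le\mu+\lambda^s\le2^{1-s/6}$. For uniform $Z$ the walk is stationary, and consecutive positions given by $Y$ are at least $s$ steps apart. So the fraction of such strings is at most $\mu\,(2^{1-s/6})^{18}$, and their number is at most $2^{r+|V|-3s+18}$.

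These strings can be enumerated given $z$, $r$ and $Y$, and our $Z$ is one of them. By (C2),
\[
H(Z\mid z)\le r+|V|-3s+O(\log(2\nu)).
\]
Substitute this into~\eqref{eq:chain} for a seed with $H(U_y\mid z)=r$. The result is $s/4<O(\log(2\nu))$, which is false when $C_0$ is large.
\end{proof}

\section{Lower bound}\label{sec:lower}

Part (a) of Theorem~\ref{thm:lower} is a covering argument of the kind used in~\cite{DGV,KP}. Part (b) follows Canetti, Even and Goldreich~\cite{CEG}.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
(a) Let $t$ be the number of queries and $a=2e+1\le k/2$. Assume that $t\le n/(2a)$, since otherwise we are done. As long as some query contains between $1$ and $a$ surviving elements, delete these elements. Each query triggers this at most once, so at least $n/2\ge k$ elements survive. Afterwards every query contains either no survivor or more than $a$ of them.

Choose $g=\lfloor k/(2a)\rfloor\ge1$ disjoint groups of $a$ survivors. For one of the groups, say $E$, at most $t/g$ queries meet $E$ and no other group. Suppose that $t/g\le k/2$. Form $K$ from all the groups together with one survivor outside $E$ from each of these queries. Then $|K|\le k$, and $K$ and $K\setminus E$ produce the same results. They differ in $2e+1$ elements, so the decoder misclassifies more than $e$ elements for one of them. Hence $t>gk/2=\Omega(k^2/e)$.

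(b) Let the algorithm use $\nu$ random bits, and put $L=\lfloor\delta2^\nu\rfloor$. Then $2L+1\le2^\nu$. Run the algorithm on the zero function with $2L+1$ different random strings. Suppose that $(2L+1)t<2^{m-1}$. The function that is $0$ at the points read and $1$ elsewhere then has mean greater than $1/2$, and it produces the same outputs. Each of the $2L+1$ strings fails for one of the two functions, whereas each function has at most $L$ failing strings. This is impossible, so $(2L+1)t\ge2^{m-1}$. In particular $L\ge1$, and therefore $3\delta2^\nu t\ge2^{m-1}$.
\end{proof}

\section{Discussion of results and open directions}\label{sec:future}

For local retrieval and for sampling, two-sided guarantees can now be had with the same polylogarithmic overhead as one-sided ones. The main question that remains is whether the iterated vote can be replaced by a single vote. That would give lossless expanders of polylogarithmic degree with $k\polylog n$ right vertices. Our analysis does not yield them, because each stage may fail for a constant fraction of its seeds and later stages cannot repair the damage.

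A second question concerns the exponents. Random hash functions need only $O(\log(n/k))$ queries per element when $\ell=\Theta(k)$, while the exponent in Theorem~\ref{thm:main} depends on the small constant $\zeta$ of the incidence theorem. A compressor with fewer seeds would improve it directly.

\end{document}
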